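\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exm}[thm]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ts}{\mathsf T}
\newcommand{\Fs}{\mathsf F}
\newcommand{\Gs}{\mathsf G}
\newcommand{\per}{\mathrm{per}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\fr}{\operatorname{frac}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The stationary ground states of the Gaussian surface\\ on a random substrate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the discrete Gaussian surface on $\ZZ^d$ whose heights are shifted by independent uniform
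phases, a standard model of an elastic medium pinned by periodic disorder. We determine its
stationary ground states of zero slope in every dimension $d\ge2$. When $d\le4$, which includes the
three-dimensional Bragg glass, there is exactly one up to an additive integer. Its gradient is a
function of the disorder, and is the limit in probability of those of the Dirichlet and periodic
ground states. Moreover, all boundary conditions of sublinear size, even if chosen with knowledge of
the disorder, produce this gradient outside a set of edges of vanishing density. When $d\ge5$, the
stationary ground states form a circle of mutually incongruent states. As one goes around the circle,
the sites jump in infinite blocks, distributed as the trees of the uniform spanning forest. The proofs
use a certificate of optimality whose slack edges form a uniform spanning tree.
\end{abstract}

\section{Introduction}

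The number of ground states of a disordered system in infinite volume has been approached from
three directions.

$\bullet$ Fisher and Huse~\cite{FH} call two ground states \emph{incongruent} if they differ on a
positive density of edges, and argue that short-range systems have no such pairs. Newman and
Stein~\cite{NS} relate the presence of many states to \emph{chaotic size dependence}, the failure of
finite-volume states to converge. For the Edwards--Anderson spin glass these questions have proved
very hard; see~\cite{ADNS} for the half-plane.

$\bullet$ They also arise for an elastic medium pinned by periodic disorder, such as a crystal
surface on a disordered substrate~\cite{TD} or the Bragg glass of vortex lines~\cite{GLD}. For these
systems the replica variational approximation breaks replica symmetry in dimensions two to
four~\cite{GLD}.

$\bullet$ Exact ground state computations point to a single state. Middleton~\cite{Mid} observes
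that in two dimensions the configuration in a fixed window stabilizes as the sample grows. In three
dimensions, McNamara, Middleton and Zeng~\cite{MMZ} observe domain walls that do not fill space.

This paper settles both questions, in dimensions $d\le4$, for the basic lattice model of such a
medium. It also shows that the answer on incongruence is reversed when $d\ge5$.

Let us define the model. Fix $d\ge2$ and let $\Lambda_L=[-L,L]^d\cap\ZZ^d$. The \emph{substrate}
$t=(t_x)_{x\in\ZZ^d}$ consists of independent uniform elements of $\RR/\ZZ$. Let $\Lambda$ be a finite
set with outer vertex boundary $\partial\Lambda$. For $\psi:\Lambda\cup\partial\Lambda\to\RR$, set
\[
H_\Lambda(\psi)=\frac12\sum_{xy}(\psi_x-\psi_y)^2,
\]
where the sum is over the edges meeting $\Lambda$. The function $\psi$ is a \emph{ground state in
$\Lambda$} if $\psi_x\equiv t_x$ modulo $1$ for all $x\in\Lambda$, and if
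$H_\Lambda(\psi)\le H_\Lambda(\psi+h)$ for all integer-valued $h$ supported in $\Lambda$. Its boundary
values are arbitrary real numbers. A function on $\ZZ^d$ is a \emph{ground state} if it is one in every
finite set. We write $\varphi_L$ for the ground state in $\Lambda_L$ with zero boundary values, and
$\varphi_L^\per$ for the minimizer on the torus with vertex set $\Lambda_L$. Both are almost surely
unique, the second up to an additive integer.

Tilting the boundary values changes the state for a trivial reason, so we fix the slope to be zero.
A sequence of functions $\psi_L$ on $\Lambda_L$, with $L\to\infty$ possibly along a subsequence, is
\emph{flat} if
\[
\sum_{x\in\Lambda_L}\psi_L(x)^2=o(L^{d+2}).
\]
A function on $\ZZ^d$ is flat if its restrictions are. A slope $p\in\RR^d$ reduces to this case on
replacing $t_x$ by $t_x-p\cdot x$. A \emph{stationary ground state} is a random flat ground state
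$\psi$, possibly using more randomness than $t$, such that the law of $(t,\nabla\psi)$ is translation
invariant.

Section~\ref{sec:prelim} recalls what we need on spanning forests. The other sections are as follows.

\paragraph{Sections~\ref{sec:trees} and~\ref{sec:compare}: Spanning trees and comparison of ground states.}
Optimality of a ground state is certified by a field $\xi$ on the edges with $|\xi|\le\frac12$. We
choose it so that the edges where $|\xi|<\frac12$ form a uniform spanning tree, and we pass to infinite
volume. We then show that the difference with any other flat ground state is constant across all but a
zero density of these edges. The number of states is thus governed by the connectivity of the uniform
spanning forest.

\paragraph{Section~\ref{sec:low}: Uniqueness in dimensions two, three and four.}
Our main result is the following.

\begin{thm}\label{thm:low}
Let $2\le d\le4$. There is a flat ground state $\varphi$, whose gradient is a measurable and
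translation covariant function of $t$, with the following properties.
\begin{enumerate}
\item Almost surely, for every flat sequence $(\psi_L)$ of ground states in $\Lambda_L$, the proportion
of edges of $\Lambda_L$ on which $\nabla\psi_L\ne\nabla\varphi$ tends to $0$. Flatness holds as soon as
$\max_{\partial\Lambda_L}|\psi_L|=o(L)$. In particular, no two flat ground states are incongruent.
\item Every stationary ground state is almost surely equal to $\varphi$ plus an integer.
\item For every edge $e$, the probabilities $\PP(\nabla\varphi_L(e)\ne\nabla\varphi(e))$ and
$\PP(\nabla\varphi^\per_L(e)\ne\nabla\varphi(e))$ tend to $0$.
\end{enumerate}
\end{thm}

Corollary~\ref{cor:temp} adds that the periodic Gibbs measures at low temperature are locally close to
$\varphi$, uniformly in the volume.

\paragraph{Section~\ref{sec:high}: The circle of ground states in higher dimensions.}
When $d\ge5$, let $\delta_\infty>0$ be the probability that two neighboring sites lie in different trees
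of the uniform spanning forest. We write $\fr$ for the fractional part.

\begin{thm}\label{thm:high}
Let $d\ge5$. There are fields $\varphi:\ZZ^d\to\RR$ and $U:\ZZ^d\to(0,1)$, measurable and translation
covariant functions of $t$, such that the surfaces
\[
\varphi^w_x=\varphi_x+\lceil w-U_x\rceil,\qquad w\in\RR,
\]
have the following properties.
\begin{enumerate}
\item The level sets of $U$ are distributed as the trees of the uniform spanning forest. Given these
sets, the values of $U$ on them are independent and uniform.
\item Almost surely, every $\varphi^w$ is a flat ground state with spatial mean $w$. The edges on which
$\nabla\varphi^w\ne\nabla\varphi^{w'}$ have density $2\delta_\infty\,\alpha(1-\alpha)$, where
$\alpha=\fr(w-w')$.
\item Every stationary ground state almost surely has a spatial mean $W$ and is equal to $\varphi^W$.
\item For all $w$ and $x$, the ground state in $\Lambda_L$ with constant boundary value $w$ is equal to
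$\varphi^w$ at $x$ with probability tending to $1$.
\end{enumerate}
\end{thm}

The proofs use both the quadratic energy and the uniform law of the phases. We do not exclude flat
ground states that differ from $\varphi$ by walls of zero density, and we do not prove uniqueness at
positive temperature.

\emph{Connection to earlier work.}
Translation covariant states were introduced as a tool by Aizenman and Wehr~\cite{AW}. Uniqueness of
gradient states of given slope is studied by Sheffield~\cite{She} without disorder, and proved by Cotar
and K\"ulske~\cite{CK} for disordered real-valued fields with uniformly convex interactions. Neither
setting contains the present model. The works of Garban and Sep\'ulveda~\cite{GS} on shifted
integer-valued fields, and of Dembin, Elboim, Hadas and Peled~\cite{DEHP} on minimal surfaces in random
environments, bound fluctuations. We know of no earlier proof of Theorem~\ref{thm:low} in any of the
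three dimensions, nor of the classification in Theorem~\ref{thm:high}.

Several ingredients are classical. Ground states of this model are computed by network flow
methods~\cite{RB}. The Voronoi cells of the lattices attached to a graph are described by Bacher, de la
Harpe and Nagnibeda~\cite{BHN}. The tiling of a zonotope by parallelotopes goes back to
Shephard~\cite{Shep}, and the version defined by a generic linear form is that of Backman, Baker and
Yuen~\cite{BBY}. De Jong and Shokrieh~\cite{dJS} use such a tiling to compute the second moment of a
Voronoi cell. We reprove the short statements that we need. Finally, Wiese and Fedorenko~\cite{WF}
relate \emph{driven} periodic media to loop-erased walks by field theory, whereas our results concern
equilibrium.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and operators}

We use two finite graphs $\Gs$: the torus, and the \emph{wired} graph of a finite set
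$\Lambda\subset\ZZ^d$, in which all sites outside $\Lambda$ are merged into one vertex $\partial$. On
the torus, $\partial$ is an arbitrary vertex. We write $V$ for the set of the other vertices and $E$ for
the set of edges. Functions on $V$ are extended by $0$ at $\partial$.

An \emph{edge field} is an antisymmetric function on oriented edges. Scalar products and norms of edge
fields count each edge once. We set $\nabla f(x,y)=f_y-f_x$, denote by $\nabla^*$ the adjoint of
$\nabla$, and let $\Delta=\nabla^*\nabla$. For integer-valued $h$ supported in $\Lambda$,
\begin{equation}\label{eq:expand}
H_\Lambda(\psi+h)-H_\Lambda(\psi)=\ip{\Delta\psi}{h}+\tfrac12\|\nabla h\|_2^2 .
\end{equation}
Constants $C$ depend on $d$ only, unless stated otherwise. Densities and spatial means are limits along
the boxes $\Lambda_L$.

We use two standard facts. First, a nonnegative stationary field whose spatial mean is almost surely
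zero vanishes almost surely. Second, let $Y_L$ and $Y$ be measurable functions of a random variable $s$
with values in a Polish space. If $(s,Y_L)$ converges in law to $(s,Y)$, then $Y_L\to Y$ in
probability, as one sees by approximating $Y$ by continuous functions of $s$.

\subsection{Uniform spanning trees and forests}\label{sec:usf}

References for this section are~\cite{BLPS,LP}. Let $\Ts_L$ be the uniform spanning tree of the wired
graph of $\Lambda_L$. It converges locally in law to the \emph{uniform spanning forest} $\Fs$, which is
stationary and has only infinite trees.

\begin{thm}[\cite{Pem}]\label{thm:pem}
If $d\le4$, then $\Fs$ is almost surely connected. If $d\ge5$, it has infinitely many trees, and the
probability that $x$ and $y$ lie in the same tree tends to $0$ as $|x-y|\to\infty$.
\end{thm}

Connections also converge: for all sites $x,y$,
\begin{equation}\label{eq:connections}
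\lim_{r\to\infty}\limsup_{L\to\infty}
\PP\bigl(x,y\text{ are joined in }\Ts_L\setminus\{\partial\}\text{, but not inside }\Lambda_r\bigr)=0 .
\end{equation}
For $d\le4$ this follows from Theorem~\ref{thm:pem}. For $d\ge5$ it follows from Wilson's algorithm,
since two independent random walks are transient and have finitely many common sites.

For $\rho\ge1$, let $\delta(\rho)$ be the probability that the origin and a given neighbor are not joined
in $\Ts_\rho\setminus\{\partial\}$. Set $\delta(0)=1$. By Theorem~\ref{thm:pem}, $\delta(\rho)\to0$ when
$d\le4$. When $d=2$, Wilson's algorithm and the discrete Beurling estimate~\cite{LL} give
\begin{equation}\label{eq:beurling}
\delta(\rho)\le C\rho^{-1/2}.
\end{equation}
Let $\Ts$ be the uniform spanning tree of a wired box containing $u+\Lambda_\rho$, or of a torus
strictly containing it. Contracting edges stochastically decreases the tree on the remaining
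edges~\cite{BLPS}. Hence, for every edge $e$ at $u$,
\begin{equation}\label{eq:domination}
\PP\bigl(\text{the ends of $e$ are not joined by $\Ts$ inside }u+\Lambda_\rho\bigr)\le\delta(\rho).
\end{equation}

The next result is used in Section~\ref{sec:high} only. Two trees of $\Fs$ are \emph{adjacent} if an edge
of $\ZZ^d$ joins them. A \emph{chain} is a path in the resulting graph on the trees.

\begin{thm}[\cite{BKPS,HP}]\label{thm:chains}
If $5\le d\le8$, then almost surely any two trees of $\Fs$ are adjacent. If $d\ge9$, then almost surely,
for every $k$, any two distinct trees are joined by $k$ chains of length $d$ with disjoint interiors.
\end{thm}

The first part is due to Benjamini, Kesten, Peres and Schramm. The second is a case of the criterion of
Hutchcroft and Peres for \emph{faithful ubiquity}. Consider a finite simple graph with marked boundary
vertices, all of whose subgraphs satisfy
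\[
(d-8)\,\#\{\text{edges}\}\le(d-4)\,\#\{\text{unmarked vertices}\}.
\]
By that criterion, it almost surely embeds injectively in the graph on the trees, with any prescribed
distinct trees as images of the marked vertices. For $k$ parallel paths of length $d$ between two marked
vertices, the condition holds because $(d-8)d\le(d-4)(d-1)$.

\section{Ground states and spanning trees}\label{sec:trees}

\subsection{Stresses}

\begin{defi}
A \emph{stress} for $\psi$ in $\Lambda$ is an edge field $\xi$, defined on the edges meeting $\Lambda$,
such that $|\xi|\le\frac12$ and $\nabla^*\xi=\Delta\psi$ on $\Lambda$. An edge is \emph{slack} if
$|\xi_e|<\frac12$.
\end{defi}

\begin{lem}\label{lem:stress}
A function $\psi$ with $\psi\equiv t$ on a finite set $\Lambda$ is a ground state in $\Lambda$ if and only
if it has a stress. The same holds on the torus.
\end{lem}

\begin{proof}
If $\xi$ is a stress and $h$ is integer-valued, then
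\[
|\ip{\Delta\psi}{h}|=|\ip{\xi}{\nabla h}|\le\tfrac12\|\nabla h\|_1\le\tfrac12\|\nabla h\|_2^2,
\]
so that~\eqref{eq:expand} is nonnegative.

Conversely, taking $h=\pm\one_S$ in~\eqref{eq:expand} gives
$|\ip{\Delta\psi}{\one_S}|\le\frac12\|\nabla\one_S\|_1$ for all $S\subset V$. Let $f\in\RR^V$, and
integrate this over the sets $\{f>s\}$ and $\{f<-s\}$ for $s>0$. We obtain
$\ip{\Delta\psi}{f}\le\frac12\|\nabla f\|_1$. The right-hand side is the support function of the compact
convex set
\[
\mathcal Z=\nabla^*\bigl([-\tfrac12,\tfrac12]^E\bigr)\subset\RR^V .
\]
Therefore $\Delta\psi\in\mathcal Z$.
\end{proof}

\subsection{Finite case}

In this subsection $\Gs$ is a wired box or a torus, and $\varphi$ denotes $\varphi_L$ or
$\varphi_L^\per$. Fix an edge field $g$ whose sum $g(C)$ along every oriented cycle $C$ is nonzero. For
a spanning tree $T$ and an oriented edge $e\notin T$, let $C_{T,e}$ be the cycle of $T\cup\{e\}$,
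oriented like $e$.

\begin{prop}\label{prop:finite}
The vector $(\Delta\varphi(x))_{x\in V}$ is uniform on $\mathcal Z$. Almost surely, a unique stress $\xi$
for $\varphi$ maximizes $\ip{g}{\xi}$, and its slack edges form a uniform spanning tree $\Ts$. Given
$\Ts$, the values $(\xi_e)_{e\in\Ts}$ are independent and uniform on $(-\frac12,\frac12)$, and
\begin{equation}\label{eq:rule}
\xi_e=\tfrac12\sgn g(C_{\Ts,e})\qquad\text{for }e\notin\Ts .
\end{equation}
\end{prop}

\begin{proof}
On the torus, subtract $\varphi_\partial$ from $\varphi$ and $t_\partial$ from $t$; the phases on $V$
remain independent and uniform. In both cases, $\varphi$ is then the shortest element of a uniform coset
of $\ZZ^V$ in $\RR^V$, for the norm $\|\nabla\cdot\|_2$. It is thus uniform on the Voronoi cell of
$\ZZ^V$. By Lemma~\ref{lem:stress}, the invertible map $\Delta$ sends this cell onto $\mathcal Z$. This
proves the first claim.

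For a spanning tree $T$, let $P_T$ be the set of edge fields that are slack on $T$ and
satisfy~\eqref{eq:rule} off $T$. The incidence matrix of a spanning tree has determinant $\pm1$. So
$\nabla^*$ maps $P_T$ injectively and affinely onto a subset of $\mathcal Z$ of volume $1$.

Let $\xi\in P_T$, and let $\xi'\ne\xi$ satisfy $|\xi'|\le\frac12$ and $\nabla^*\xi'=\nabla^*\xi$. Then
$\xi'-\xi$ is divergence free, so that
\[
\ip{g}{\xi'-\xi}=\sum_{e\notin T}(\xi'_e-\xi_e)\,g(C_{T,e})<0 .
\]
Thus $\xi$ is the unique maximizer in its fiber, and the sets $\nabla^*P_T$ are disjoint.

It remains to see that they cover almost all of $\mathcal Z$. Given $X\in\mathcal Z$, take a maximizer
$\xi$ that is an extreme point of the fiber above $X$. Its slack edges contain no cycle, since otherwise
one could push flow around that cycle in both directions. If there are fewer than $|V|$ of them, then
$X$ lies in one of finitely many proper affine subspaces. Otherwise they form a spanning tree $T$. For
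$e\notin T$, one may then push flow around $C_{T,e}$ in the direction that decreases $|\xi_e|$, and
maximality gives~\eqref{eq:rule}. Hence $\xi\in P_T$.
\end{proof}

To pass to infinite volume we need to bound the quadratic form
\[
Q(f)=\EE\ip{f}{\Delta\varphi}^2=\EE\ip{\nabla f}{\xi}^2 .
\]
Let $\tau$ be the number of spanning trees of $\Gs$. Let $N(u,v)$ be the number of connected spanning
subgraphs that have two more edges than a tree and contain three internally disjoint paths from $u$
to~$v$.

\begin{lem}\label{lem:variance}
We have $Q(f)=\sum_{\{u,v\}}K(u,v)(f_u-f_v)^2$, where the sum is over pairs of distinct vertices of
$\Gs$ and
\[
K(u,v)=\sum_{e\text{ joining }u\text{ and }v}\EE\xi_e^2+\frac{N(u,v)}{2\tau}.
\]
Moreover, choose integers $\rho_u\ge0$ such that $u+\Lambda_{\rho_u}$ lies in the box, or strictly in
the torus. Then
\begin{equation}\label{eq:Qbound}
Q(f)\le C\sum_{u\in\Lambda_L}\Bigl(\max_{v\in u+\Lambda_{\rho_u}}(f_u-f_v)^2+\delta(\rho_u)f_u^2\Bigr).
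\end{equation}
In particular, $Q(f)\le C\|f\|_2^2$.
\end{lem}

\begin{proof}
Expand the square. The diagonal terms give the first part of $K$. By Proposition~\ref{prop:finite}, an
off-diagonal term involving an edge of $\Ts$ has mean zero. What remains is
\[
\frac1\tau\sum_T\ \sum_{e\ne e'\notin T}\xi_e\nabla f(e)\;\xi_{e'}\nabla f(e'),
\]
with $\xi$ given by~\eqref{eq:rule}. We group the terms according to the subgraph $T\cup\{e,e'\}$.

Suppose that it has two edge-disjoint cycles. Then $e$ runs over one of them and $e'$ over the other.
Along each cycle, $\xi$ is constant and $\nabla f$ sums to zero, so the contribution vanishes.

Otherwise its cycles form three internally disjoint paths from a vertex $u$ to a vertex $v$. Let
$g_1,g_2,g_3$ be the sums of $g$ along them; these are distinct. The edges $e,e'$ lie on two different
paths $i,j$, and the third path $k$ lies in $T$. Summing $\nabla f$ along the paths, the contribution is
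\[
\frac{(f_v-f_u)^2}{4\tau}\sum_{(i,j,k)}\sgn(g_i-g_k)\sgn(g_j-g_k)=\frac{(f_v-f_u)^2}{2\tau},
\]
because the product of signs is $-1$ exactly when $g_k$ is the middle value. This proves the formula.

Taking $f=\one_u$ gives $\sum_vK(u,v)=\EE\,\Delta\varphi(u)^2\le d^2$ for $u\in\Lambda_L$. Next let
$\rho_u\ge1$, and consider a subgraph counted by $N(u,v)$ with $v\notin u+\Lambda_{\rho_u}$. Delete the
first edges $e,e'$ of two of its three paths. This leaves a spanning tree in which the path between the
ends of $e$ goes through $v$. The tree and the pair $(e,e')$ determine the subgraph,
so~\eqref{eq:domination} gives
\[
\sum_{v\notin u+\Lambda_{\rho_u}}K(u,v)\le C\delta(\rho_u).
\]
This also holds when $\rho_u=0$. To obtain~\eqref{eq:Qbound}, assign each pair to an end $u$ at which
$|f|$ is largest, and use $(f_u-f_v)^2\le4f_u^2$ when $v\notin u+\Lambda_{\rho_u}$.
\end{proof}

\begin{exm}
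The formula for $Q$ holds on any finite connected graph. Take one vertex $u$ joined to $\partial$ by
three edges. Then $\Delta\varphi(u)$ is uniform on $[-\frac32,\frac32]$ and has variance $\frac34$. The
formula gives $\frac1{12}+\frac14+\frac14+\frac16=\frac34$.
\end{exm}

\subsection{Infinite case}\label{sec:infinite}

Let $\gamma$ be an edge field on $\ZZ^d$ with independent standard Gaussian values. Give each tree of
$\Fs$ an independent uniform label in $(0,1)$, and let $U_x$ be the label of the tree of $x$. For an
oriented edge $e=(x,y)$, set
\begin{equation}\label{eq:xi}
\xi_e=
\begin{cases}
\text{an independent uniform variable on }(-\frac12,\frac12)&\text{if }e\in\Fs,\\
\frac12\sgn\gamma(C_{\Fs,e})&\text{if $e\notin\Fs$ and $x,y$ are in the same tree},\\
\frac12\sgn(U_y-U_x)&\text{if $x,y$ are in different trees}.
\end{cases}
\end{equation}
The triple $(\Fs,U,\xi)$ is stationary.

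\begin{prop}\label{prop:infinite}
One can define on the same probability space a function $\varphi:\ZZ^d\to\RR$ with
$\Delta\varphi=\nabla^*\xi$, such that the following holds.
\begin{itemize}
\item \emph{Case $d\le4$.} The field $(\nabla\varphi,\Fs,\xi)$ is stationary, $\nabla\varphi_L$ converges
locally in law to $\nabla\varphi$, and $\varphi_x=o(|x|)$ almost surely.
\item \emph{Case $d\ge5$.} The field $(\varphi,\Fs,U,\xi)$ is stationary, $\varphi_L$ converges locally in
law to $\varphi$, $\EE\varphi_0^2<\infty$, and the spatial mean of $\varphi$ is almost surely $0$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Convergence of the stress.} In the wired graph of $\Lambda_L$, give each edge at $\partial$ an
independent uniform label. Let $g=\gamma$ on inner edges. On an edge oriented towards $\partial$, let $g$
be $M$ times its label. We choose $M$, depending on $\gamma$ and the labels, so large that the labels
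decide the sign of $g$ on every cycle through $\partial$. The field $g$ is independent of $t$. Let
$\xi^L$ and $\Ts_L$ be given by Proposition~\ref{prop:finite}; then $\Ts_L$ is independent of $\gamma$
and of the labels.

Each component of $\Ts_L\setminus\{\partial\}$ is attached to $\partial$ by one edge, and inherits its
label. On inner edges, rule~\eqref{eq:rule} then reads exactly as~\eqref{eq:xi}.
By~\eqref{eq:connections}, $\xi^L$ converges locally in law to $\xi$. Thus the bounded field
$X^L=\Delta\varphi_L$ converges locally in law to $X=\nabla^*\xi$. It remains to recover $\varphi_L$ from
$X^L$. We write $G_L$ for the inverse of $\Delta$ on $\Lambda_L$, and $Q_L$ for the form of
Lemma~\ref{lem:variance}.

\emph{Case $d\ge5$.} We have $\varphi_L(x)=\ip{G_L(x,\cdot)}{X^L}$, and $G_L(x,\cdot)$ converges in
$\ell^2$ to the Green function $G(x,\cdot)$. The bound $Q_L(f)\le C\|f\|_2^2$ passes to the limit for
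finitely supported $f$. Hence $f\mapsto\ip fX$ extends to a bounded map from $\ell^2$ to $L^2(\PP)$. Set
$\varphi_x=\ip{G(x,\cdot)}{X}$. This field is jointly stationary with $(\Fs,U,\xi)$. Truncating
$G(x,\cdot)$ shows that $(\varphi_L,\xi^L)$ converges locally in law to $(\varphi,\xi)$, and so
$\Delta\varphi=X$. The average of $G(x,\cdot)$ over $x\in\Lambda_n$ tends to $0$ in $\ell^2$. The spatial
mean of $\varphi$, which exists by the ergodic theorem, is therefore $0$.

\emph{Case $d\le4$.} Fix an edge $e=(x,y)$. In this step $|u|$ is the distance from $u$ to $x$, and
constants may depend on $e$. We have $\nabla\varphi_L(e)=\ip{a^L}{X^L}$ with
$a^L=G_L(y,\cdot)-G_L(x,\cdot)$. Let $a$ be the solution of $\Delta a=\one_y-\one_x$ on $\ZZ^d$ that
vanishes at infinity. By the asymptotics of the Green function and of the potential kernel~\cite{LL},
\[
|a(u)|\le C(1+|u|)^{1-d},\qquad|\nabla a|\le C(1+|u|)^{-d}\text{ near }u .
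\]
On $\Lambda_L$ we have $a^L=a-b^L$, where $b^L$ is harmonic, and $|b^L|\le CL^{1-d}$ by the maximum
principle. Let $\chi_R$ be the cutoff equal to $1$ for $|u|\le R$, to $0$ for $|u|\ge2R$, and affine in
$|u|$ in between. We claim that $f=a^L-\chi_Ra$ satisfies
\begin{equation}\label{eq:tail}
\lim_{R\to\infty}\limsup_{L\to\infty}Q_L(f)=0 .
\end{equation}
For $d=3,4$, this follows from $\|f\|_2^2\le C(R^{2-d}+L^{2-d})$.

For $d=2$ we use~\eqref{eq:Qbound}. Take $\rho_u=0$ if $|u|<R$, or if $u$ is within distance $2\sqrt L$
of the boundary. At these sites $|f_u|\le C/L$, so they contribute at most $C(R^2+L^{3/2})L^{-2}$. At the
other sites take $\rho_u=\lfloor|u|^{1/4}\rfloor$. There $|f_u|\le C/|u|$. By the gradient estimate for
harmonic functions, on $u+\Lambda_{\rho_u}$ we have
\[
|\nabla f|\le C\bigl(|u|^{-2}+L^{-3/2}\bigr)\le C|u|^{-3/2}.
\]
By~\eqref{eq:beurling}, these sites contribute at most
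$C\sum_{|u|\ge R}(|u|^{-5/2}+|u|^{-17/8})\le CR^{-1/8}$. This proves~\eqref{eq:tail}.

By~\eqref{eq:tail}, $\ip{\chi_Ra}{X}$ converges in $L^2(\PP)$ to a variable $\eta_e$, and
$(\nabla\varphi_L,\xi^L)$ converges locally in law to $(\eta,\xi)$. In particular $\eta=\nabla\varphi$
for a function $\varphi$ with $\varphi_0=0$ and $\Delta\varphi=X$. The definition of $\eta$ commutes with
translations, so $(\eta,\Fs,\xi)$ is stationary.

Since $X$ is the divergence of a bounded stationary field, its conditional mean given the invariant
$\sigma$-field is zero. The same then holds for $\eta$. The variable $\nabla\varphi_L(e)$ is a linear
function of a uniform point of a convex body, and its second moment is bounded in $L$. All its moments
are therefore bounded~\cite{Bor}, and $\eta_e$ has moments of all orders. Fix $p>d$, and interpolate
$\varphi$ multilinearly. By the ergodic theorem, the functions $z\mapsto\varphi(nz)/n$ almost surely have
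gradients that are bounded in $L^p_{\mathrm{loc}}$ and tend weakly to $0$. They vanish at $0$, so by
Morrey's compact embedding they tend to $0$ locally uniformly. That is, $\varphi_x=o(|x|)$.
\end{proof}

\section{Comparing two ground states}\label{sec:compare}

This section is deterministic. Let $\varphi$ and $\psi$ be ground states in $\Lambda_L$ for the same
substrate, and let $\xi$ be a stress for $\varphi$. The function $h=\psi-\varphi$ is integer-valued on
$\Lambda_L$. For an edge $e$ with both ends in $\Lambda_L$, let $n_e=|\nabla h(e)|$, and define the
\emph{cost}
\begin{equation}\label{eq:cost}
c_e=n_e^2-\tfrac12n_e+\xi_e\nabla h(e)\ \ge\ n_e(n_e-1)+n_e\bigl(\tfrac12-|\xi_e|\bigr)\ \ge\ 0 .
\end{equation}
The following is an inequality of Caccioppoli type.

\begin{lem}\label{lem:rigid}
Consider such pairs along a sequence $L\to\infty$, and suppose that the differences $h$ form a flat
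sequence. Then, for every $\varepsilon\in(0,1)$,
\[
\sum_{e\subset\Lambda_{(1-\varepsilon)L}}c_e=o(L^d).
\]
\end{lem}

\begin{proof}
Let $\xi'$ be a stress for $\psi$. Take $\chi:\ZZ^d\to[0,1]$ equal to $1$ on
$\Lambda_{(1-\varepsilon)L}$ and to $0$ outside $\Lambda_{L-1}$, with $|\nabla\chi|\le2/(\varepsilon L)$.
The field $\nabla h+\xi-\xi'$ is divergence free in $\Lambda_L$, so
\[
\ip{\nabla h+\xi-\xi'}{\nabla(\chi^2h)}=0 .
\]
Denote by a bar the average over the two ends of an edge. Then
$\nabla(\chi^2h)=\overline{\chi^2}\,\nabla h+2\bar h\bar\chi\,\nabla\chi$. Since $|\xi'|\le\frac12$, on
each edge we have
\[
(\nabla h+\xi-\xi')\nabla h\ge c_e,\qquad|\nabla h+\xi-\xi'|\le n_e+1\le2+\sqrt{c_e}.
\]
Using $\bar\chi^2\le\overline{\chi^2}$, we deduce that
\[
\sum_e\overline{\chi^2}c_e\le\sum_e\bigl(4+2\bar\chi\sqrt{c_e}\bigr)|\bar h\nabla\chi|
\le\frac12\sum_e\overline{\chi^2}c_e+\sum_e\bigl(4|\bar h\nabla\chi|+2|\bar h\nabla\chi|^2\bigr).
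\]
By flatness, $\sum_e|\bar h\nabla\chi|^2=o(L^d)$. By the Cauchy--Schwarz inequality,
$\sum_e|\bar h\nabla\chi|=o(L^d)$ as well.
\end{proof}

We also need a maximum principle.

\begin{lem}\label{lem:max}
Suppose that a slack edge of $\xi$ leaves every nonempty subset of $\Lambda_L$. If $m$ is an integer and
$|\psi-\varphi|\le m$ on $\partial\Lambda_L$, then $|\psi-\varphi|\le m$ on $\Lambda_L$.
\end{lem}

\begin{proof}
Suppose that $S=\{x\in\Lambda_L:h_x\ge m+1\}$ is not empty. The function $h$ drops by at least $1$ along
each edge leaving $S$, so $\ip{\nabla h}{\nabla\one_S}\ge\|\nabla\one_S\|_1$. On the other hand, if
$\xi'$ is a stress for $\psi$, then
\[
\ip{\nabla h}{\nabla\one_S}=\ip{\xi'-\xi}{\nabla\one_S}<\|\nabla\one_S\|_1,
\]
because one of these edges is slack. This is a contradiction. The lower bound is proved in the same way.
\end{proof}

\section{Uniqueness in dimensions two, three and four}\label{sec:low}

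In this section $d\le4$, and $(\varphi,\Fs,\xi)$ is given by Proposition~\ref{prop:infinite}. By
Lemma~\ref{lem:stress}, $\varphi$ is a flat ground state for the substrate $\varphi$ modulo $1$. The
gradient of this substrate has the law of $\nabla t$. Adding a constant to a substrate and to its ground
states changes nothing in what follows.

\subsection{Proof of Points 1 and 2 of Theorem~\ref{thm:low}}

\emph{No incongruent states.} Call an edge \emph{$R$-good} if its ends are joined by a path of $\Fs$
having at most $R$ edges, all of which satisfy $|\xi|\le\frac12-\frac1R$. The forest is connected and all
its edges are slack, so every edge is $R$-good for $R$ large. By the ergodic theorem, the edges that are
not $R$-good have a density $q_R$. This density decreases with $R$ and its mean tends to $0$. Hence
$q_R\to0$ almost surely.

Fix a realization for which $q_R\to0$ and $\varphi_x=o(|x|)$. Let $(\psi_L)$ be any flat sequence of ground
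states, and let $h=\psi_L-\varphi$. Consider an $R$-good edge of $\Lambda_{(1-2\varepsilon)L}$ on which
$\nabla h\ne0$, with $L$ large. Then $\nabla h\ne0$ on some edge $e'$ of its path, and $c_{e'}\ge1/R$
by~\eqref{eq:cost}. A given $e'$ arises in this way from at most $CR^d$ edges. The number of these
$R$-good edges is thus at most
\[
CR^{d+1}\sum_{e'\subset\Lambda_{(1-\varepsilon)L}}c_{e'},
\]
which is $o(L^d)$ by Lemma~\ref{lem:rigid}. The proportion of edges of $\Lambda_L$ on which
$\nabla h\ne0$ is therefore at most $q_R+C\varepsilon+o(1)$. Letting $R\to\infty$ and
$\varepsilon\to0$, we see that it tends to $0$.

Suppose now only that $\max_{\partial\Lambda_L}|\psi_L|=o(L)$. An edge of $\Fs$ leaves every nonempty
finite set, so Lemma~\ref{lem:max} gives $\max_{\Lambda_L}|\psi_L|=o(L)$. The sequence is then flat.

\emph{Measurability.} Take two copies of $(\varphi,\Fs,\xi)$ that are conditionally independent given
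$\nabla\varphi$ modulo $1$. Their gradients are jointly stationary, and they are flat ground states for
the same substrate. By the above, the set of edges where the gradients differ has density zero. Being
stationary, it is empty. Hence $\nabla\varphi=\Gamma(\nabla\varphi\bmod1)$ for a measurable map $\Gamma$,
which is covariant by stationarity.

From now on $\varphi$ is defined from $t$ by $\nabla\varphi=\Gamma(\nabla t)$, with
$\varphi_0\in[0,1)$ congruent to $t_0$. This proves Point~1.

\emph{Uniqueness.} If $\psi$ is a stationary ground state, the set $\{\nabla\psi\ne\nabla\varphi\}$ is
stationary, and has density zero by Point~1. It is therefore empty, which proves Point~2.\qed

\subsection{Proof of Point 3 of Theorem~\ref{thm:low}}

\emph{Dirichlet case.} Inside the box, $\nabla t$ is $\nabla\varphi_L$ modulo $1$. By
Proposition~\ref{prop:infinite}, $(\nabla t,\nabla\varphi_L(e))$ converges in law to
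$(\nabla t,\Gamma_e(\nabla t))$. Approximating $\Gamma_e$ by continuous functions, we obtain that
$\nabla\varphi_L(e)-\nabla\varphi(e)$ tends to $0$ in probability. This difference is an integer.

\emph{Periodic case.} We first prove flatness. Let $m_L$ be the mean of $\varphi^\per_L$. Take a real
orthonormal Fourier basis $(f_k)_{k\in\Lambda_L}$ of the torus, with $f_0$ constant. The eigenvalues of
$\Delta$ satisfy $\lambda_k\ge|k|^2/(CL^2)$. Moreover $|f_k|\le CL^{-d/2}$ and
$|\nabla f_k|\le C|k|L^{-1-d/2}$. We have
\[
L^{-d-2}\,\EE\sum_x\bigl(\varphi^\per_L(x)-m_L\bigr)^2
=L^{-d-2}\sum_{k\ne0}\frac{Q(f_k)}{\lambda_k^2}
\le CL^{2-d}\sum_{k\ne0}\frac{Q(f_k)}{|k|^4}.
\]
Since $Q(f_k)\le C$, this tends to $0$ when $d=3,4$. When $d=2$, inequality~\eqref{eq:Qbound} gives
$Q(f_k)\le C(\rho^2|k|^2L^{-2}+\delta(\rho))$ for every $\rho<L$. So $Q(f_k)\to0$ for each $k$, and we
conclude by dominated convergence.

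Every subsequence thus has a further subsequence along which $\varphi^\per_L-\lfloor m_L\rfloor$ is almost
surely flat. It is a ground state in $\Lambda_{L-1}$. By Point~1, the expected proportion of edges on
which $\nabla\varphi^\per_L\ne\nabla\varphi$ tends to $0$.

Fix $\varepsilon>0$. Since $\nabla\varphi(e)$ is determined by $\nabla t(e)$ up to an integer, there is a
function $Y$ of finitely many phases such that $\PP(Y\ne\nabla\varphi(e))\le\varepsilon$. Let $Y_z$ be
its translate by $z$. Consider those $z$ for which $e+z$ and the sites used by $Y_z$ lie in $\Lambda_L$.
By translation invariance on the torus, $\PP(\nabla\varphi^\per_L(e+z)\ne Y_z)$ is the same for all of
them. Its average over $z$ is at most $\varepsilon+o(1)$. Taking $z=0$ gives
$\PP(\nabla\varphi^\per_L(e)\ne\nabla\varphi(e))\le2\varepsilon+o(1)$.\qed

\subsection{Low temperatures}

Given $t$, let $\psi_{L,\beta}$ be sampled from the Gibbs measure on the torus. It has weight
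$e^{-\beta H}$ on the configurations congruent to $t$, taken up to an additive integer.

\begin{cor}\label{cor:temp}
Let $2\le d\le4$. For every edge $e$, every $\beta\ge2$ and every integer $R\ge1$,
\[
\limsup_{L\to\infty}\PP\bigl(\nabla\psi_{L,\beta}(e)\ne\nabla\varphi(e)\bigr)
\le\delta(R)+CR^d\beta^{-1/2}.
\]
In particular, the left-hand side tends to $0$ as $\beta\to\infty$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:low}, we may replace $\varphi$ by $\varphi^\per_L$. Apply
Proposition~\ref{prop:finite} with independent Gaussian values of $g$, so that all laws are translation
invariant. Let $h=\psi_{L,\beta}-\varphi^\per_L$. By~\eqref{eq:expand}, the excess energy is
\[
\mathcal E(h)=\sum_e\bigl(\xi_e\nabla h(e)+\tfrac12n_e^2\bigr).
\]
It is at least $\frac12\sum_ec_e$, and at least $\frac12\sum_{e\in\Ts}n_e(n_e-1)$. Since $h$ is determined
by its gradient on $\Ts$,
\[
\sum_he^{-\mathcal E(h)}\le\Bigl(\sum_{n\in\ZZ}e^{-|n|(|n|-1)/2}\Bigr)^{|\Lambda_L|}\le4^{|\Lambda_L|}.
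\]
Also $\sum_he^{-\beta\mathcal E(h)}\ge1$. So the Gibbs average of $e^{(\beta-1)\mathcal E}$ is at most
$4^{|\Lambda_L|}$. By Jensen's inequality and translation invariance, $\EE c_{e'}\le C/\beta$ for every
edge $e'$. Take $s=\beta^{-1/2}$. By~\eqref{eq:cost},
\[
\PP\bigl(e'\in\Ts,\ \nabla h(e')\ne0\bigr)
\le\PP\bigl(e'\in\Ts,\ |\xi_{e'}|>\tfrac12-s\bigr)+\PP(c_{e'}\ge s)\le C\beta^{-1/2}.
\]
We conclude by~\eqref{eq:domination} and a union bound over the edges within distance $R$ of $e$.
\end{proof}

\section{The circle of ground states in higher dimensions}\label{sec:high}

We now prove Theorem~\ref{thm:high}. Let $d\ge5$, and let $(\varphi,\Fs,U,\xi)$ be given by
Proposition~\ref{prop:infinite}. Let $t$ be $\varphi$ modulo $1$. By the convergence in law of
$\varphi_L$, these phases are independent and uniform.

\subsection{The surfaces $\varphi^w$ are ground states}

Let $h=\lceil w-U\rceil$. It is constant on each tree. If $x,y$ are neighbors with $U_x<U_y$, then
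$\xi(x,y)=\frac12$ and $\nabla h(x,y)\in\{0,-1\}$. Hence $|\xi+\nabla h|\le\frac12$ everywhere, and
$\xi+\nabla h$ is a stress for $\varphi^w=\varphi+h$. By Lemma~\ref{lem:stress}, $\varphi^w$ is a ground
state. It is flat by the ergodic theorem.

Labels at distant sites are asymptotically independent, by Theorem~\ref{thm:pem}. So for each rational
$u\in[0,1]$, the density of $\{U<u\}$, which exists by the ergodic theorem, is almost surely equal
to~$u$. By monotonicity this holds for all $u$ at once. Consequently every level set of $U$ has density
zero, and $\varphi^w$ has spatial mean $w$ for all $w$.

\subsection{There are no other stationary ground states}

Let $\psi$ be a stationary ground state. Couple it with $(\varphi,\Fs,U,\xi)$, conditionally
independently given $t$, and let $h=\psi-\varphi$. The costs~\eqref{eq:cost} form a nonnegative stationary
field, whose spatial mean is zero by Lemma~\ref{lem:rigid}. Thus $c_e=0$ for every edge. This means that
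either $\nabla h(e)=0$, or $\nabla h(e)=\pm1$ and $\xi_e=\mp\frac12$.

By~\eqref{eq:xi}, $h$ is then constant on each tree, and $h_y-h_x\in\{0,-1\}$ for neighbors $x,y$ with
$U_x<U_y$. Set $\theta=h+U$, and view $\theta$ and $U$ as functions of the trees. For adjacent trees $A$
and $B$, in either order, we obtain
\begin{equation}\label{eq:adjacent}
\theta_B-\theta_A\le\fr(U_B-U_A).
\end{equation}

\begin{lem}
Almost surely, inequality~\eqref{eq:adjacent} holds for all pairs of trees.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:chains}, we may suppose that $d\ge9$. Call a chain $A=A_0,A_1,\dots,A_d=B$
\emph{ordered} if $\fr(U_{A_i}-U_A)$ increases with $i$. Along an ordered chain, the numbers
$\fr(U_{A_{i+1}}-U_{A_i})$ add up to $\fr(U_B-U_A)$. Summing~\eqref{eq:adjacent} along it thus gives the
claim for $A$ and $B$.

Condition on $\Fs$, $U_A$ and $U_B$. A given chain is ordered with probability
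$\fr(U_B-U_A)^{d-1}/(d-1)!>0$, and these events are independent for chains with disjoint interiors. By
Theorem~\ref{thm:chains}, an ordered chain exists almost surely. There are countably many pairs of trees.
\end{proof}

It follows that $W=\inf\theta$ is finite and that $W\le\theta\le W+1$. The set $\{\theta=W+1\}$ is
determined by $\nabla\theta$, and so is stationary. It lies in a level set of $U$, and so has density
zero. Hence it is empty. We obtain $W\le h+U<W+1$, that is $h=\lceil W-U\rceil$. Thus $\psi=\varphi^W$,
and $W$ is the spatial mean of $\psi$. This proves Point~3.

\subsection{End of the proof of Theorem~\ref{thm:high}}

Take a second copy of $(\varphi,\Fs,U,\xi)$, conditionally independent of the first given $t$. For each
rational $w$, its surface of index $w$ is a stationary ground state with mean $w$. By Point~3 it is equal
to $\varphi^w$. These surfaces determine $\varphi=\varphi^0$ and
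$U_x=\inf\{w>0:\varphi^w_x>\varphi_x\}$. So $\varphi$ and $U$ are measurable functions of $t$, and they are
covariant by stationarity. Point~1 holds by construction.

Being a covariant function of independent variables, $U$ is ergodic. The empirical law of $(U_x,U_y)$ over
the edges $xy$ therefore converges almost surely. Under its limit, the two labels are independent and
uniform with probability $\delta_\infty$, and are otherwise equal and uniform. The difference
$\varphi^w-\varphi^{w'}$ is a function of $U$ that takes one value on an arc of length $\alpha$ of
$\RR/\ZZ$, and another on the complementary arc. The density of the edges where its gradient is nonzero
is thus $2\delta_\infty\alpha(1-\alpha)$, simultaneously for all $w$ and $w'$. This completes Point~2.

Finally, $(t,\varphi_L(x))$ converges in law to $(t,\varphi_x)$, and $\varphi_x$ is a function of $t$. So
the integer $\varphi_L(x)-\varphi_x$ tends to $0$ in probability. The ground state with boundary value $w$
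is obtained by adding $w$ to the state $\varphi_L$ of the substrate $t-w$. It therefore converges in
probability to $w$ plus the state $\varphi$ of that substrate. This limit is a stationary ground state for
$t$ with mean $w$, and is equal to $\varphi^w$ by Point~3. This proves Point~4.\qed

\end{document}
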